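\documentclass[11pt]{amsart}

\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\GG}{\mathbf G}
\newcommand{\TT}{\mathbf T}
\newcommand{\BB}{\mathbf B}
\newcommand{\HH}{\mathbf H}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
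\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Cusp forms of level one and type $E_7$]{Cusp forms of level one with monodromy group $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many regular algebraic self-dual cuspidal
automorphic representations of $\GL_{56}$ over $\Q$ which are unramified
at every finite prime and have algebraic monodromy group of type $E_7$.
They give compatible systems of conductor one and type $E_7$ in the
cohomology of smooth projective varieties. The same method applies to
$G_2\subset\GL_7$.

The construction starts from a Hilbert modular form over a septic field
ramified only at $313$. The ramification at $313$ is then removed by a
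trianguline deformation inside the exceptional group.
\end{abstract}

\maketitle

\section{Introduction}

Let $\GG$ be a reductive group. A basic problem is to decide whether $\GG$
is the Zariski closure of the image of a Galois representation arising from
a motive or an automorphic form. For the exceptional groups this goes back
to a question of Serre \cite[8.8]{Serre}. The problem becomes more rigid
when the conductor is prescribed. The extreme case is conductor one over
$\Q$, where each $\ell$-adic representation must be unramified outside
$\ell$ and crystalline at $\ell$. On the automorphic side this means a cusp
form for $\GL_n(\Z)$.

Much is known when ramification is allowed. Dettweiler and Reiter \cite{DR}
realized $G_2$, and Yun \cite{Yun} realized $G_2$, $E_7$ and $E_8$, by
specializing rigid local systems. Gross and Savin \cite{GS} approached
$G_2$ through automorphic forms with a Steinberg component. Patrikis
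\cite{Patrikis} constructed geometric $\ell$-adic representations of all
exceptional types by deformation theory with auxiliary primes. Compatible
systems of type $E_6$ over CM fields were constructed by Boxer, Calegari,
Emerton, Levin, Madapusi Pera and Patrikis \cite{E6}. None of these
constructions gives conductor one over $\Q$.

In conductor one there are precise predictions. Assuming conjectures of
Arthur and Langlands, Chenevier and Renard \cite{CR} count the level one
cusp forms of type $G_2$, and Shan \cite{Shan} counts those of type $F_4$.
The general problem is stated as \cite[Question~2]{Shan}. These counts use
automorphic forms on the exceptional group itself, and they depend on a
conjectural transfer to $\GL_n$. To our knowledge, no cusp form, motive or
compatible system over $\Q$ of conductor one and type $E_7$ was known to
exist.

We prove existence for $E_7$ and $G_2$, working directly on $\GL_n$. Write
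$r_{\ell,\iota}(\pi)$ for the Galois representation attached to $\pi$ and
to an isomorphism $\iota:\overline\Q_\ell\simeq\mathbb C$.

\begin{theorem}\label{thm:main}
Let $\GG_0\subset\GL_n$ be the simply connected group of type $E_7$ with
$n=56$, or the group of type $G_2$ with $n=7$. Put $p=313$ and fix
$\iota:\overline\Q_p\simeq\mathbb C$. There are infinitely many regular
algebraic self-dual cuspidal automorphic representations $\pi$ of
$\GL_n(\A_\Q)$, with distinct infinitesimal characters, such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\pi$ is unramified at every finite prime;
\item the Zariski closure of the image of $r_{p,\iota}(\pi)$ is conjugate
to $\Gm\cdot\GG_0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:motive}
For $n=56$, the representations $\pi$ can be chosen with the following
properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The $r_{\ell,\iota}(\pi)$ form a compatible system of conductor one.
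\item The monodromy group is $\Gm\cdot E_7$ for $\ell=p$ and the fixed
$\iota$, and also for a set of primes $\ell$ of positive density.
\item Up to a Tate twist, $r_{p,\iota}(\pi)$ is a subquotient of the
\'etale cohomology of a smooth projective scheme over $\Q$.
\end{enumerate}
\end{corollary}

These are the only exceptional groups that can act irreducibly in such a
statement. Distinct Hodge--Tate weights force all weight multiplicities to
be one, which excludes $F_4$ and $E_8$, and self-duality then excludes
$E_6$. We obtain nothing about irregular forms.

The case of $G_2$ is much easier. The principal $\SL_2$ acts irreducibly in
dimension $7$, so one can deform a symmetric power of a level one elliptic
modular form, as Boxer, Calegari and Gee \cite{BCG} do for classical
groups. In dimension $56$ the principal $\SL_2$ acts reducibly, and we use
a disconnected subgroup of type $A_1^7$ with component group
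$\Z/7\rtimes\Z/3$. The component group cuts out a number field, which must
ramify somewhere. We choose a field ramified only at $p=313$, and produce
an automorphic representation ramified only at $p$ by a congruence with a
CM form. Such congruences were used to prove automorphy of tensor products
by Dieulefait \cite{Dieulefait}. A computation with one unit forces the
reduction modulo $p$ to be irreducible.

We then remove the ramification at $p$ by varying the weight
$p$-adically. This is a version, for the group $\GG_0$, of the method of
killing ramification along an eigenvariety used by Newton and Thorne
\cite{NT}. The initial representation has repeated Frobenius eigenvalues,
and we do not assume that it is potentially diagonalizable. We therefore
move locally, and keep track of automorphy with the patched eigenvariety of
Breuil, Hellmann and Schraen \cite{BHS1}. The global lift comes from the
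method of Khare and Wintenberger \cite{KW}, as adapted to exceptional
groups in \cite{E6}.

\section{Preliminaries}

For a field $F$ let $G_F$ be its absolute Galois group. The cyclotomic
character $\epsilon$ has Hodge--Tate weight $1$. Coefficients lie in a
finite extension $\Lambda$ of $\Q_\ell$, enlarged whenever necessary, with
integers $\cO$ and residue field $\F$. Irreducible means absolutely
irreducible, and ramification refers to finite places. A representation is
\emph{regular} if its labelled Hodge--Tate weights are distinct. For
crystalline representations of a local Galois group, $r\sim r'$ means that
they lie on a common irreducible component of a crystalline lifting ring.
These rings have smooth generic fibres, so $\sim$ is an equivalence
relation.

Let $(\GG_0,V)$ be $\SL_2$, $G_2$ or simply connected $E_7$, with its
representation of dimension $n=2$, $7$ or $56$. The weights of $V$ have
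multiplicity one. Put $\GG=\Gm\cdot\GG_0\subset\GL(V)$, let $\mathfrak g_0$
be the Lie algebra of $\GG_0$, and let $\nu:\GG\to\GG/\GG_0\simeq\Gm$ be
the quotient map. On scalars, $\nu(t)=t^2$ if $n$ is even and $\nu(t)=t$ if
$n=7$. A $\GG$-valued Galois representation $\rho$ is \emph{normalized} if
$\nu\circ\rho$ equals $\epsilon^{1-n}$ in the first case and
$\epsilon^{-3}$ in the second. It is \emph{odd} if the fixed space in
$\mathfrak g_0$ of every complex conjugation has dimension equal to the
number of positive roots. After enlarging $\Lambda$, a compact subgroup of
$\GG(\Lambda)$ can be conjugated into $\GG(\cO)$.

Over a CM field $E$, \emph{polarized} will mean totally odd and conjugate
self-dual with multiplier $\epsilon^{1-n}$. If $\rho$ is a normalized
representation over a totally real subfield of $E$, then
$V\circ\rho|_{G_E}$ is polarized. \emph{Automorphic} means attached to a
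regular algebraic polarized cuspidal representation. Automorphy is
unchanged by a soluble CM or totally real base change which preserves
irreducibility \cite[Lemma~2.2.2]{BLGGT}. We use local--global
compatibility at all finite places \cite{Car1,Car2}, and the following
cases of \cite[Theorems~4.2.1, 4.4.1, 2.3.1 and 2.3.2]{BLGGT}.

\begin{theorem}\label{thm:BLGGT}
Let $\ell>2(n+1)$. Let $E$ be a CM field such that $\zeta_\ell\notin E$ and
the places of $E^+$ above $\ell$ split in $E$. Let $r'$ be an
$n$-dimensional polarized automorphic representation of $G_E$ whose
reduction $\bar r$ is irreducible on $G_{E(\zeta_\ell)}$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $r'$ is potentially diagonalizable above $\ell$, then every
finitely ramified, regular, polarized, potentially diagonalizable lift of
$\bar r$ is automorphic.
\item Suppose in addition that $\bar r$ is unramified outside $\ell$.
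Prescribe a regular, crystalline, potentially diagonalizable lift at one
place over each $\ell$-adic place of $E^+$. Then $\bar r$ has a polarized
automorphic lift which is unramified outside $\ell$ and is related by
$\sim$ to the prescribed lifts.
\item Suppose instead that $r'$ is unramified outside $\ell$ and
crystalline above $\ell$. The ring of polarized deformations which are
unramified outside $\ell$ and lie on the local components of $r'$ above
$\ell$ is finite over $\cO$. Its $\overline\Q_\ell$-points are automorphic.
\end{enumerate}
\end{theorem}

The next proposition is the Khare--Wintenberger argument in the form we
need.

\begin{proposition}\label{prop:KW}
Let $F$ be totally real and let $\bar\rho:G_F\to\GG(\F)$ be odd,
normalized and unramified outside $\ell$. For $v\mid\ell$ let $\rho_v$ be a
normalized crystalline lift of $\bar\rho|_{G_{F_v}}$ with $V\circ\rho_v$
regular. Let $E/F$ be a soluble CM extension, and let $r'$ be a lift of
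$V\circ\bar\rho|_{G_E}$ as in Theorem~\textup{\ref{thm:BLGGT}(3)}. Assume
that
\[
 r'|_{G_{E_w}}\sim V\circ\rho_v|_{G_{E_w}}
 \qquad\text{for all }w\mid v\mid\ell.
\]
Then $\bar\rho$ has a normalized lift $\rho$, unramified outside $\ell$,
which lies on the same crystalline component as $\rho_v$ for each
$v\mid\ell$, and $V\circ\rho$ is automorphic.
\end{proposition}

\begin{proof}
Since $\ell>2(n+1)$, the trace form of $V$ is nondegenerate on
$\mathfrak g_0$ over $\F$. Thus $\mathfrak g_0$ is a self-dual direct
summand of $\mathfrak{gl}(V)$ containing no nonzero scalar. By Schur's
lemma, neither $\mathfrak g_0$ nor $\mathfrak g_0(1)$ has nonzero
$G_F$-invariants. Let $R$ be the universal ring for deformations with the
stated conditions. By \cite[Proposition~4.2.6]{BG}, oddness and regularity
give $\dim R\geq1$. That bound comes from a presentation over the local
lifting rings, which are equidimensional, so it persists when one component
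is chosen at each place.

Let $R'$ be the ring of Theorem~\ref{thm:BLGGT}(3). Composition with $V$
and restriction to $G_E$ give a map $R'\to R$. Over $R/\mathfrak m_{R'}R$
the universal representation has finite image, since this holds on $G_E$.
Its traces are therefore finite in number and integral over $\F$. These
traces generate $R$ topologically. Indeed, traces generate the deformation
ring of the irreducible representation $V\circ\bar\rho$, and that ring
surjects onto $R$ because $H^1(\mathfrak g_0)$ injects into
$H^1(\mathfrak{gl}(V))$. Hence $R$ is finite over $R'$, and so over $\cO$.
As $\dim R\geq1$, it has a $\overline\Q_\ell$-point $\rho$. Automorphy
follows from Theorem~\ref{thm:BLGGT}(3) and soluble descent.
\end{proof}

In conductor one, large monodromy follows from irreducibility once the
weight is general. Let $\TT$ be a maximal torus of $\GG$.

\begin{lemma}\label{lem:monodromy}
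There is a finite Weyl-invariant union $\Omega$ of hyperplanes in
$X_*(\TT)\otimes\Q$, each containing the central cocharacters, with the
following property. Let $\rho:G_\Q\to\GG(\Lambda)$ be normalized,
unramified outside $\ell$ and crystalline at $\ell$, with $V\circ\rho$
irreducible. If the Hodge--Tate cocharacter of $\rho$ is not in $\Omega$,
then the image of $\rho$ is Zariski dense.
\end{lemma}

\begin{proof}
There are finitely many conjugacy classes of connected semisimple subgroups
$\HH_0\subset\GG_0$. Choose $\Omega$ to contain every cocharacter conjugate
into $\Gm\cdot\HH_0$ for some $\HH_0$ of smaller rank than $\GG_0$.

Let $\HH$ be the Zariski closure of the image. A crystalline representation
with finite image is unramified. Hence $\pi_0(\HH)$ cuts out an everywhere
unramified extension of $\Q$, and $\HH$ is connected. By irreducibility and
normalization, $\HH=\Gm\cdot\HH_0$ with $\HH_0$ semisimple. The Hodge--Tate
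cocharacter factors through $\HH$, so $\HH_0$ has full rank. By the theorem
of Borel and de Siebenthal, a proper connected semisimple subgroup of full
rank has a larger center than $\GG_0$. Schur's lemma excludes this.
\end{proof}

\section{Trianguline deformations and crystalline lifts}

In this section $\ell=p$ is odd. For a finite extension $K/\Qp$ and
$\bar r:G_K\to\GL_n(\F)$, let $U_\tri(\bar r)$ be the set of pairs
$(r,\delta)$ in which $r$ is a trianguline lift with regular parameter
$\delta$, in the sense of \cite[\S2.2]{BHS1}. Let $X_\tri(\bar r)$ be its
Zariski closure. By \cite[Th\'eor\`eme~2.6]{BHS1}, $U_\tri(\bar r)$ is
smooth and Zariski open in $X_\tri(\bar r)$. By the construction in that
proof, a triangulated deformation of one of its points over an Artinian
$\Lambda$-algebra $A$ defines an $A$-point of $U_\tri(\bar r)$.

Now let $K$ be a subfield of $\Qp(\zeta_p)$ containing $\Qp$. Call a
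crystalline representation of $G_K$ \emph{generic} if its Frobenius
eigenvalues satisfy $\varphi_i/\varphi_j\notin\{1,p\}$ for $i\neq j$. Let
$\rho_0:G_{\Qp}\to\GG(\cO)$ be normalized, with $V\circ\rho_0$ regular and
crystalline over $K$. Put $\bar r=V\circ\bar\rho_0$.

\begin{lemma}\label{lem:generic}
There is a normalized lift $y$ of $\bar\rho_0$ such that
$V\circ y|_{G_K}$ is generic and is related by $\sim$ to
$V\circ\rho_0|_{G_K}$, and such that the following holds. The
$(\varphi,\Gamma)$-module of $y$ over the Robba ring $\cR$ reduces to a
Borel subgroup $\BB\supset\TT$, with parameter
$\delta:\Qp^\times\to\TT(\Lambda)$. For a suitable $\BB$-stable flag in
$V$, the resulting triangulation has weights $k_1>\dots>k_n$.
\end{lemma}

\begin{proof}
The filtered module of $\rho_0$ consists of a homomorphism
$\tau:\Gal(K/\Qp)\to\GG_0$, a Frobenius element $\Phi\in\GG$ commuting with
$\tau$, and a filtration. The last is a point $\BB'$ of the flag variety
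$\mathcal B$ of $\GG$. The centralizer $\mathbf Z$ of $\tau$ in $\GG_0$ is
connected and of full rank, because $\Gal(K/\Qp)$ is cyclic and $\GG_0$ is
simply connected.

Every infinitesimal deformation of $(\Phi,\BB')$ in the irreducible variety
$\Phi\mathbf Z\times\mathcal B$ is a successive extension of admissible
filtered modules. It is therefore admissible, and comes from a deformation
of $\rho_0$. Consequently any nonempty conjugation-invariant Zariski open
condition on $(\Phi,\BB')$ holds at some point $y$ on the component through
$\rho_0$ of the potentially crystalline lifting ring. Since the weights of
$V$ are distinct, we can require that the eigenvalues of $\Phi$ on $V$ be
generic, and that $\BB'$ be opposite to every Borel subgroup containing
$\Phi$.

Take $\TT$ to be the centralizer of $\Phi$. It contains the image of
$\tau$. Choose $\BB\supset\TT$. The Hodge filtration is split by a
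cocharacter of $\BB\cap\BB'$ whose weight spaces in $V$ are lines. The
opposite flag has stabilizer $\BB$ in $\GG$. It is stable under $\Phi$ and
$\tau$, and is in general position with the Hodge filtration. By
\cite{Berger} and \cite[\S2.4]{BC} it defines a triangulation with
decreasing weights. This triangulation is a section of the flag bundle
of $V$. After inverting Fontaine's element $t$, the section lies in the
closed subbundle with fibre $\GG/\BB$. Since $\cR$ is a domain, it lies
there over $\cR$. This is the required reduction to $\BB$.
\end{proof}

\begin{proposition}\label{prop:local}
Fix $(y,\delta)$ as in Lemma~\textup{\ref{lem:generic}} and a real number
$b$. There is a normalized crystalline lift $z:G_{\Qp}\to\GG(\cO)$ of
$\bar\rho_0$, with $V\circ z$ generic and trianguline of parameter
$\delta'$, such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\delta'(p)=\delta(p)$, and the weights satisfy $k'_i-k'_{i+1}>b$;
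\item the Hodge--Tate cocharacter of $z$ is not in $\Omega$;
\item the restrictions to $G_K$ of $(V\circ y,\delta)$ and
$(V\circ z,\delta')$ lie on the same connected component of
$U_\tri(\bar r|_{G_K})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the smooth rigid space of characters
$\Qp^\times\to\TT$ having the same composite with $\nu$ as $\delta$. Let
$\mathcal Z$ be the rigid space of pairs $(\rho,\delta'')$ in which $\rho$
is a normalized lift of $\bar\rho_0$, $\delta''\in\mathcal T$, and
$(V\circ\rho,\delta'')\in U_\tri(\bar r)$. By genericity $\delta$ is a
regular parameter, so $(y,\delta)\in\mathcal Z$.

We claim that $\mathcal Z\to\mathcal T$ has a formal section through
$(y,\delta)$. Suppose that the $\BB$-valued $(\varphi,\Gamma)$-module has
been deformed over an Artinian algebra $A$. Let $A'\to A$ be a surjection
with one-dimensional kernel, and fix a lift of the parameter to $A'$. Lift
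the matrices of $\varphi$ and of a topological generator of $\Z_p^\times$
to $\BB(\cR\otimes A')$, with these torus parts. The obstruction to making
the two operators commute lies in $H^2$ of the Lie algebra of the unipotent
radical of $\BB$. That module is a successive extension of modules
$\cR(\delta_i/\delta_j)$ with $i\neq j$. Their $H^2$ vanishes by
genericity and local duality \cite{Liu}. Thus the deformation extends.
Infinitesimal deformations of \'etale modules are \'etale, and the
equivalence with Galois representations respects tensor products. We
therefore obtain $\GG$-valued deformations of $y$, which proves the claim.

By Artin approximation \cite[Theorem~1.2]{Artin}, there is an analytic
section through $(y,\delta)$ on a polydisc $D\subset\mathcal T$ around
$\delta$. Restriction to $G_K$ composes parameters with the norm. After
shrinking $D$ these parameters remain regular, so we obtain a morphism
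$D\to U_\tri(\bar r|_{G_K})$. Thus (3) holds for every point of $D$.

Put $\TT_0=\TT\cap\GG_0$ and let $\omega$ be the Teichm\"uller character.
On $\Z_p^\times$ we have $\delta(x)=\mu(x)\kappa(\omega(x))$, where $\mu$
is the Hodge--Tate cocharacter and $\kappa\in X_*(\TT_0)$. For
$\mu_1\in X_*(\TT_0)$ define $\delta'$ by
\[
 \delta'(p)=\delta(p),\qquad
 \delta'|_{\Z_p^\times}=\mu+p^N\kappa+(p-1)p^N\mu_1 .
\]
Since $x^{p^N}\to\omega(x)$ uniformly, we can fix $N$ so that
$\delta'\in D$ for every $\mu_1$. The cocharacters of $\TT_0$ which order
the weights of $V$ in the same way as $\mu$ form a nonempty open cone.
Choose $\mu_1$ far inside this cone, in such a way that
$\delta'|_{\Z_p^\times}\notin\Omega$. Let $z$ be the value of the section
at $\delta'$.

The representation $V\circ z$ is trianguline with strictly decreasing
integral weights, hence de Rham \cite[Proposition~2.3.4]{BC}. Its graded
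pieces are crystalline, so it is semistable. Its Frobenius eigenvalues are
$\delta_i(p)p^{-k_i'}$, and their valuations differ by more than $1$ when
the gaps are large. Thus the monodromy operator vanishes, and $V\circ z$ is
crystalline and generic.
\end{proof}

\section{Removing tame ramification at \texorpdfstring{$p$}{p}}

We now globalize Proposition~\ref{prop:local}.

\begin{theorem}\label{thm:lowering}
Let $p>2(n+1)$, let $C$ be a totally real subfield of $\Q(\zeta_p)$, and
let $K$ be its completion at $p$. Let $\rho_0:G_\Q\to\GG(\cO)$ be odd,
normalized and unramified outside $p$. Put $r_0=V\circ\rho_0$ and assume
that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $r_0$ is automorphic, and $r_0|_{G_K}$ is crystalline;
\item $\bar r_0$ is irreducible on $G_{\Q(\zeta_p)}$;
\item the field cut out by $\ad\bar r_0|_{G_C}$ does not contain $\zeta_p$.
\end{enumerate}
Then $\bar\rho_0$ has normalized lifts $\rho$ with Zariski dense image such
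that $V\circ\rho$ is automorphic of level one. The gaps between the
Hodge--Tate weights of $V\circ\rho$ can all be made arbitrarily large.
\end{theorem}

\begin{proof}
Choose distinct primes $a,a'\equiv3\pmod4$ such that $-a$ and $-a'$ are
nonzero squares modulo $p$, and put $E=C(\sqrt{-a},\sqrt{-a'})$. Then
$E/E^+$ is unramified and $[E^+:\Q]$ is even. The $p$-adic places of $E^+$
split in $E$ and have completion $K$. Conditions (2) and (3) persist over
$E$, since $\Q(\sqrt{-a},\sqrt{-a'})$ is linearly disjoint from every field
unramified outside $p$. There is a definite unitary group of rank $n$ for
$E/E^+$ which is quasi-split at all finite places, and $r_0|_{G_E}$ comes
from an everywhere unramified form on this group \cite{Labesse}. Make the
level sufficiently small at one auxiliary split place $u$.

We recall the patched objects of \cite[\S3]{BHS1}. There is a ring
$R_\infty$ with rigid generic fibre
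\[
 \fX_\infty=\fX_u\times\prod_{v\mid p}\fX_v\times\mathbb U,
\]
where $\fX_u$ and $\fX_v$ are local lifting spaces and $\mathbb U$ is an
open polydisc. It is an algebra over a power series ring $S_\infty$ with
augmentation ideal $\mathfrak a$. It acts on a unitary Banach
representation $\Pi_\infty$ of $\prod_v\GL_n(K)$, and
$\Pi_\infty[\mathfrak a]$ is the completed cohomology localized at
$\bar r_0$. For regular Hodge--Tate weights $\mathbf k$, with associated
algebraic representation $W_{\mathbf k}$, let $M(\mathbf k)$ be the dual of
$\Hom_{\prod_v\GL_n(\cO_K)}(W_{\mathbf k},\Pi_\infty)$. We use three facts.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The module $M(\mathbf k)$ is finite projective over $S_\infty[1/p]$.
Its support is a union of irreducible components of the locus in
$\fX_\infty$ which is crystalline of weight $\mathbf k$. At a point of the
support, the spherical Hecke operators act through the crystalline
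Frobenius. See \cite[\S4]{CEGGPS} and \cite[\S3.2]{BHS2}.
\item Let $X_p$ be the space of pairs $(x,\delta)$ such that $\delta$,
after the standard shift, occurs in the Jacquet module of the locally
analytic vectors of $\Pi_\infty[\mathfrak m_x]$. Then $X_p$ is a union of
irreducible components of
$\fX_u\times\prod_vX_\tri(\bar r_0|_{G_K})\times\mathbb U$
\cite[Th\'eor\`eme~3.21]{BHS1}.
\item An eigenvector in this Jacquet module whose character is dominant,
locally algebraic and of non-critical slope is locally algebraic
\cite[Theorem~4.4.5]{Emerton}. If the valuations of the $\delta_i$ at a
uniformizer are fixed, the slope is non-critical once all weight gaps are
large.
\end{enumerate}

Choose $(y,\delta)$ by Lemma~\ref{lem:generic}. Then choose $(z,\delta')$
by Proposition~\ref{prop:local}, with $b$ large enough for (P3). Denote
their weights by $\mathbf k$ and $\mathbf k'$. The representation
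$r_0|_{G_E}$ gives a point $x_0$ in the support of $M(\mathbf k)$. Form
$x_y$ and $x_z$ by replacing every $p$-adic coordinate of $x_0$ with
$V\circ y|_{G_K}$ and $V\circ z|_{G_K}$ respectively. The $u$-coordinate of
$x_0$ lies on a unique component of $\fX_u$
\cite[Lemma~1.3.2]{BLGGT}, namely the unramified one.

The point $x_y$ lies on the same crystalline component as $x_0$, so it is
in the support of $M(\mathbf k)$. By (P1) and genericity,
$\Pi_\infty[\mathfrak m_{x_y}]$ contains the tensor product of
$W_{\mathbf k}$ with the irreducible unramified principal series attached
to $y$. Every ordering of the Frobenius eigenvalues occurs in its Jacquet
module. Thus $(x_y,\delta)\in X_p$, where parameters are now restricted to
$K$. This point lies on a unique component of the ambient space in (P2),
since $U_\tri$ is smooth. Proposition~\ref{prop:local}(3) therefore gives
$(x_z,\delta')\in X_p$.

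By (P3) and adjunction, the tensor product of $W_{\mathbf k'}$ with an
unramified principal series maps nontrivially to
$\Pi_\infty[\mathfrak m_{x_z}]$. This principal series is irreducible
because $z$ is generic. Hence $x_z$ is in the support of $M(\mathbf k')$.
Since this module is finite projective over $S_\infty[1/p]$, the component
of its support through $x_z$ has a point over $\mathfrak a$. Such a point
is a classical eigenform. It gives an automorphic lift $r'$ of
$\bar r_0|_{G_E}$, unramified outside $p$, with
$r'|_{G_{E_w}}\sim V\circ z|_{G_K}$ for all $w\mid p$.

Apply Proposition~\ref{prop:KW} over $\Q$ with the local lift $z$. We
obtain $\rho$, unramified outside $p$ and crystalline at $p$, with
$V\circ\rho$ automorphic. It has level one by local--global compatibility,
and its image is Zariski dense by Lemma~\ref{lem:monodromy}.
\end{proof}

\section{The septic field and residual irreducibility}

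From now on $p=313$. In this section and the next, $\GG_0$ has type $E_7$.
Let $\Delta$ be the group of maps $x\mapsto ax+b$ of $\F_7$ with
$a\in\{1,2,4\}$. Let $F=\Q(\alpha)$, where $\alpha$ is a root of
\[
 Q(x)=x^7-x^6-15x^5+20x^4+33x^3-22x^2-32x-8 .
\]
We use the following numerical facts, which are a finite computation: $F$
is totally real, its discriminant is $313^4$, and its Galois closure $L$
has group $\Delta$. (The discriminant of $Q$ is $2^6\cdot313^4$, and a
Newton polygon shows that $2$ is unramified.) The cubic subfield $C$ of $L$
lies in $\Q(\zeta_p)$, and $L$ is its Hilbert class field; compare the
table in \cite{Shanks}. We have
\[
 Q(x)\equiv(x-95)(x-185)^3(x-201)^3\pmod{313}.
\]
Thus $p\cO_F=\fp_0\fp_1^3\fp_2^3$, with $\alpha\equiv95\pmod{\fp_0}$. The
field $L$ has seven primes above $p$, each with the same completion $K$
as $C$.

\begin{lemma}\label{lem:characters}
Let $\chi:G_F\to\overline\F_p^\times$ be unramified outside $p$. If $13$
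divides the order of $\chi$ on inertia at one of the $\fp_i$, then it does
so at all three.
\end{lemma}

\begin{proof}
As $p-1=24\cdot13$, we can fix a surjection $\F_p^\times\to\F_{13}$.
Reduction at the primes above $p$ gives a $\Delta$-equivariant map
$\cO_L^\times\to\F_{13}^7$. Units have norm $\pm1$, so its image lies in
the hyperplane $Y$ of vectors with sum zero. Over $\overline\F_{13}$, the
space $Y$ is the sum of the six nontrivial characters of
$\F_7\subset\Delta$. The group $\Delta$ permutes them by squaring and
Frobenius permutes them by inversion. Hence $Y$ is a simple
$\F_{13}[\Delta]$-module.

The number $2/\alpha$ is a root of
\[
 x^7+8x^6+11x^5-33x^4-40x^3+60x^2+8x-16,
\]
which takes the value $-1$ at $1$. So $1-2/\alpha$ is a unit. Its residue
at $\fp_0$ is $113$, and $113^{24}\equiv44\not\equiv1\pmod{313}$. Therefore
$\cO_L^\times$ maps onto $Y$. Taking norms to $F$, we find that the image
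of $\cO_F^\times$ in $\F_{13}^3$ is the whole plane $x_0+3x_1+3x_2=0$. By
class field theory, the $13$-parts of $\chi$ on the three inertia groups
define a linear form vanishing on this plane. Its coefficients are all zero
or all nonzero.
\end{proof}

Let $\cL_+$ and $\cL_-$ be the sets of translates in $\F_7$ of $\{1,2,4\}$
and $\{3,5,6\}$. Each is the set of lines of a $\Delta$-invariant Fano
plane. Fix $\cL\in\{\cL_+,\cL_-\}$. In the Fano model of $E_7$ (see
\cite{Manivel}) there are orthogonal roots $\beta_i$, $i\in\F_7$, and the
remaining roots other than the $-\beta_i$ are
$\frac12\sum_{i\notin J}\pm\beta_i$ with $J\in\cL$. If $U_i$ is the
standard representation of the $i$-th factor of $\SL_2^7$, then
\begin{equation}\label{eq:Fano}
 V=\bigoplus_{J\in\cL}\bigotimes_{i\in J}U_i,
 \qquad
 \mathfrak g_0=\mathfrak{sl}_2^7\oplus
 \bigoplus_{J\in\cL}\bigotimes_{i\notin J}U_i .
\end{equation}
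The group $\Delta$ preserves the roots, so it lies in the Weyl group.
Consider the elements of the normalizer of $\TT_0$ which lie over $\Delta$
and permute chosen root vectors for the $\beta_i$. They form an extension
of $\Delta$ by the $2$-group $\bigcap_i\ker\beta_i$. This splits because
$|\Delta|$ is odd. We obtain a homomorphism
$\SL_2^7\rtimes\Delta\to\GG_0$. The element $(-1,\dots,-1)$ acts as $-1$ on
$V$, so sending scalars to scalars extends it to
\begin{equation}\label{eq:embedding}
 \{(g_i)\in\GL_2^7:\det g_0=\dots=\det g_6\}\rtimes\Delta
 \longrightarrow\GG .
\end{equation}

Let $\sigma:G_F\to\GL_2(\cO)$ be an $\ell$-adic representation with
determinant $\epsilon^{-1}$. As this determinant extends to $G_\Q$, the
representation $\Ind_F^\Q\sigma$ takes values, in a suitable basis, in the
source of \eqref{eq:embedding}. Let $\rho_\sigma$ be the composite, twisted
by $\epsilon^{-27}$, and put $r_\sigma=V\circ\rho_\sigma$. Both depend on
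$\cL$. The representation $\rho_\sigma$ is normalized. By \eqref{eq:Fano},
complex conjugation has trace $-7$ on $\mathfrak g_0$. Its fixed space has
dimension $63$, so $\rho_\sigma$ is odd. If $\sigma_i$ are the seven
conjugates of $\sigma|_{G_L}$, then
\begin{equation}\label{eq:restriction}
 r_\sigma|_{G_L}=\bigoplus_{J\in\cL}W_J,\qquad
 r_\sigma|_{G_C}=\Ind_L^CW_J,\qquad
 W_J=\epsilon^{-26}\otimes\bigotimes_{i\in J}\sigma_i .
\end{equation}
Since $L\cap C(\zeta_\ell)=C$, the group $G_{C(\zeta_\ell)}$ permutes the
lines transitively. Thus $\bar r_\sigma$ is irreducible on
$G_{C(\zeta_\ell)}$ as soon as the $\overline W_J$ are irreducible and
pairwise non-isomorphic on $G_{L(\zeta_\ell)}$.

\begin{lemma}\label{lem:dihedral}
Let $\ell>3$ and suppose that $\bar\sigma=\Ind_M^F\psi$ for a quadratic
extension $M/F$. Let $\xi$ be the ratio of $\psi$ to its conjugate, and let
$\eta_i$ be the seven conjugates of the restriction to $G_L$ of the
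character of $M/F$. Assume that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item the order of $\xi$ has a prime factor greater than $3$;
\item for each $J\in\cL$, the $\eta_i$ with $i\in J$ are independent on
$G_{L(\zeta_\ell)}$.
\end{enumerate}
Then $\bar r_\sigma$ is irreducible on $G_{C(\zeta_\ell)}$.
\end{lemma}

\begin{proof}
Let $N$ be the Galois closure of $M/\Q$ and let $\Sigma=\Gal(N/L)$, an
elementary abelian $2$-group. On $G_N$, each $\bar\sigma_i$ is a sum of two
characters, with ratio $\xi_i$, and $s\in\Sigma$ sends $\xi_i$ to
$\xi_i^{\eta_i(s)}$. By (2) the $\eta_i$ are nontrivial and distinct.

The $\overline W_J$ restrict on $G_N$ to a total of $56$ characters, whose
squares are $\bar\epsilon^{-55}\prod_{i\in J}\xi_i^{\pm1}$. Suppose that
two of them agree on $G_{N(\zeta_\ell)}$. Then some product
$\prod_i\xi_i^{a_i}$, with $|a_i|\leq2$ and some $a_j\neq0$, is a power of
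$\bar\epsilon$. In particular it is $\Sigma$-invariant. Applying
$\sum_s\eta_j(s)s$ gives $\xi_j^{a_j|\Sigma|}=1$. This contradicts (1),
since $[N:M]$ divides $3\cdot2^6$. So the $56$ characters are distinct on
$G_{N(\zeta_\ell)}$. By (2), $G_{L(\zeta_\ell)}$ permutes the eight
characters in each $\overline W_J$ transitively. The criterion above
applies.
\end{proof}

By the \emph{gap} of $\sigma$ at an embedding we mean the difference of its
two Hodge--Tate weights.

\begin{proposition}\label{prop:residual}
Let $\ell=p$ and let $\sigma$ be unramified outside $p$. Suppose that
$\sigma$ is crystalline with gap $13$ at $\fp_0$, and crystalline with gaps
$1,3,5$ at $\fp_1$. Then, for at least one choice of $\cL$, the
representation $\bar r_\sigma$ satisfies conditions \textup{(2)} and
\textup{(3)} of Theorem~\textup{\ref{thm:lowering}}.
\end{proposition}

\begin{proof}
For a local field with residue field $\F_p$, let $\theta_1$ and $\theta_2$
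be fundamental characters of levels one and two. Put $\theta_-=\theta_1$
and $\theta_+=\theta_2^{p-1}$. These have orders $312=24\cdot13$ and
$314=2\cdot157$. Consider the ratio of the two inertial characters of
$\bar\sigma$, up to inversion. At $\fp_0$ it is $\theta_\pm^{13}$, by
Fontaine--Laffaille theory.

At $\fp_1$, twist by a crystalline character so that the weights are
$\{0,1\}$, $\{0,3\}$ and $\{0,5\}$. For ramification index $e$ and weights
in $[0,h]$ with $eh<p-1$, the tame inertia weights lie in $[0,eh]$
\cite{Caruso,CS}. So the inertial characters are
$\theta_1^t,\theta_1^{t'}$ or $\theta_2^{t+pt'},\theta_2^{t'+pt}$, with
$0\leq t,t'\leq15$. The determinant gives $t+t'=9$. The ratio at $\fp_1$ is
therefore $\theta_\pm^a$ with $a$ odd and $|a|\leq9$. Its order is
divisible by $13$ or $157$.

If $\bar\sigma$ were reducible, the ratio of its constituents would have
order $24$ on inertia at $\fp_0$, and order divisible by $13$ on inertia at
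$\fp_1$. This contradicts Lemma~\ref{lem:characters}. The orders also
exclude the projective images $A_4$, $S_4$ and $A_5$. By Dickson's
classification two cases remain.

Suppose first that the projective image lies between
$S=\PSL_2(\F_{p^m})$ and $\PGL_2(\F_{p^m})$. Call $i$ and $j$ equivalent if
the projectivizations of $\bar\sigma_i$ and $\bar\sigma_j$ agree up to
conjugation and a field automorphism. This relation on $\F_7$ is invariant
under translation, so it is either equality or has a single class. At a
fixed prime of $L$ above $p$, one of the $\bar\sigma_i$ has inertial ratio
$\theta_\pm^{39}$ and another has ratio $\theta_\pm^a$. These differ even
up to inversion and $p$-th powers. Hence no two indices are equivalent. By
Goursat's lemma and the perfectness of $S$, the joint projective image of
$G_L$ contains $S^7$, and so does that of $G_{L(\zeta_p)}$. The
$\overline W_J$ are then irreducible and pairwise non-isomorphic on
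$G_{L(\zeta_p)}$, for either $\cL$.

Suppose next that the projective image is dihedral, with
$\bar\sigma=\Ind_M^F\psi$. Condition (1) of Lemma~\ref{lem:dihedral} holds
by the calculation at $\fp_1$. Projective inertia at $\fp_0$ is cyclic of
order greater than $2$, so $M/F$ is unramified at $\fp_0$. Put
$X=\Hom(G_L,\{\pm1\})$ and let $X_0$ be the subspace fixed by
$\F_7\subset\Delta$. If $\eta_0\in X_0$, then $\eta_0$ is
$\Delta$-invariant. Since $|\Delta|$ is odd, the character of $M/F$ would
then extend to a quadratic character of $G_\Q$ unramified outside $p$. This
would give $M=F(\sqrt p)$, which is ramified at $\fp_0$. Thus $\eta_0$ has
nonzero image in $X/X_0$.

The group ring $\F_2[\F_7]$ acts on $X/X_0$ through $\F_8\times\F_8$.
Choose an equivariant map $X/X_0\to\F_8$ sending $\eta_i$ to $\zeta^i$,
where $\zeta$ has order $7$. The elements $\zeta+\zeta^2+\zeta^4$ and
$\zeta^3+\zeta^5+\zeta^6$ have sum $1$, so one is nonzero. For the
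corresponding $\cL$, the $\eta_i$ on each line are independent modulo
$X_0$. As $X_0$ contains the quadratic character of $L(\zeta_p)/L$,
Lemma~\ref{lem:dihedral} applies. Since $C(\zeta_p)=\Q(\zeta_p)$, this
proves condition (2) of Theorem~\ref{thm:lowering} in both cases.

Finally, let $P$ be the joint projective image of the $\bar\sigma_i$. An
element of $G_L$ which is trivial in $P$ acts on each $\bar\sigma_i$ by a
square root of $\bar\epsilon^{-1}$, hence on $\ad\bar r_\sigma$ with order
at most $2$. If condition (3) failed, $P$ would therefore have a quotient
of order $13$, because $[L(\zeta_p):L]=104$. But $P$ is a subdirect product
of groups with no central chief factor of odd order, so it has no such
quotient.
\end{proof}

\section{The initial automorphic representation}

We now construct a Hilbert modular form to which
Proposition~\ref{prop:residual} applies. We use gaps
\begin{equation}\label{eq:gaps}
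 13;\qquad 1,\ 3,\ 5;\qquad 101,\ 1001,\ w,
\end{equation}
where $w\geq10001$ is odd. Assign them to the real places of $F$ so that,
under the fixed $\iota$, the three groups belong to $\fp_0$, $\fp_1$ and
$\fp_2$.

\begin{lemma}\label{lem:regular}
If $\sigma$ has the gaps \eqref{eq:gaps}, in any order, then $r_\sigma$ is
regular.
\end{lemma}

\begin{proof}
Let $w_i$ be the gaps. The Hodge--Tate weights of $r_\sigma$ are
$\frac12(-55+\sum_{i\in J}\pm w_i)$. A coincidence gives a nontrivial
relation $\sum a_iw_i=0$ with $|a_i|\leq2$. Each of the three largest gaps
exceeds twice the sum of all smaller ones, so only $1,3,5,13$ can occur.
Two different lines give four coefficients $\pm1$, but $13>1+3+5$. A single
line gives a vanishing signed sum of at most three distinct odd positive
integers, which is also impossible.
\end{proof}

\begin{proposition}\label{prop:initial}
There is a representation $\rho_0:G_\Q\to\GG(\cO)$ satisfying all the
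hypotheses of Theorem~\textup{\ref{thm:lowering}}, with $p=313$ and $C$ the
cubic subfield of $L$.
\end{proposition}

\begin{proof}
Let $H$ be the ray class field of $F$ modulo $4\infty$. The product of the
seven complex conjugations in the abelian group $\Gal(HL/F)$ is trivial on
$L$. Choose a degree one prime $\fq$ with this Frobenius. We may assume
that its norm $q$ exceeds $p$ and that both $q-1$ and $q+1$ have a prime
factor greater than $3$. Then $q$ splits completely in $L$, and
$\fq=(\varpi)$ with $\varpi$ totally negative and $\varpi\equiv1\pmod4$.
The CM extension $M=F(\sqrt\varpi)$ of $F$ is ramified only at $\fq$, and
its roots of unity are $\pm1$. Let $\eta$ be its quadratic character.

Define a character of
$\A_F^\times M_\infty^\times\widehat\cO_M^\times$ as follows. On
$\A_F^\times$ it is $\eta$. On $\widehat\cO_M^\times$ it is the quadratic
residue character at the prime above $\fq$. On $M_\infty^\times$ it is
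$\prod_i(z_i/|z_i|)^{w_i}$, for the gaps \eqref{eq:gaps} with $w=10001$.
These prescriptions are compatible. If $x\in M^\times$ lies in this group,
then $x/\bar x$ is a root of unity. It cannot be $-1$, since $x$ has even
valuation above $\fq$. Thus $x\in F^\times$, and our character is trivial
on $x$. It therefore extends to a Hecke character of $M$. Its automorphic
induction is a Hilbert cusp form with trivial central character, unramified
outside $\fq$.

Choose $\overline\Q_q\simeq\mathbb C$ so that the place with gap $w$
corresponds to $\fq$. Let $\sigma'$ be the $q$-adic representation of this
form. Lemma~\ref{lem:dihedral} applies to it for both choices of $\cL$.
Indeed, at the place with gap $1$ the inertial ratio has order $q\pm1$,
which gives (1). A product of one, two or three distinct $\eta_i$ is
ramified at some but not all primes of $L$ above $q$, which gives (2). In
particular $\bar\sigma'$ is irreducible on $G_{F(\zeta_q)}$.

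We remove the level at $\fq$ by changing the weight there. The restriction
of $\bar\sigma'$ to $G_{F_\fq}=G_{\Q_q}$ is semisimple with determinant
$\bar\epsilon^{-1}$. So it is a sum of two characters, or is induced from
the unramified quadratic extension. In the first case, lift the characters
to crystalline characters of weights $m$ and $-1-m$. In the second, lift
the inducing character to a crystalline character with these two labelled
weights. This is possible because $m-q(1+m)$ runs through all classes
modulo $q^2-1$ which are $-1$ modulo $q-1$. In both cases we can make the
determinant $\epsilon^{-1}$ and the gap $2m+1$ at least $10001$. At the
other places above $q$, take the restrictions of $\sigma'$. All these lifts
are crystalline and potentially diagonalizable.

Let $E_0$ be an imaginary quadratic field which is split at $q$ and
ramified at a prime other than $p$ and $q$. Base change by $E_0$ preserves
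the irreducibility statements above. Apply Theorem~\ref{thm:BLGGT}(2) over
$FE_0$, and then Proposition~\ref{prop:KW} for $\GL_2$. We obtain a Hilbert
cusp form $f$ of level one, with trivial central character and gaps
\eqref{eq:gaps}. Its $q$-adic representation $\sigma_{f,q}$ lifts
$\bar\sigma'$ and is potentially diagonalizable.

Put $E=CE_0$ and take either $\cL$. By \eqref{eq:restriction}, the
irreducible representation $r_{\sigma'}|_{G_E}$ is induced from an
algebraic Hecke character, through a tower of three quadratic extensions
and one cyclic extension of degree $7$. It is regular by
Lemma~\ref{lem:regular}, so it is automorphic by \cite{AC}. The
representation $r_{\sigma_{f,q}}|_{G_E}$ is also regular and has the same
reduction. Both are potentially diagonalizable, since this property is
preserved by sums and tensor products. By Theorem~\ref{thm:BLGGT}(1),
$r_{\sigma_{f,q}}|_{G_E}$ is automorphic.

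Let $\sigma$ be the $p$-adic representation of $f$. Choose $\cL$ as in
Proposition~\ref{prop:residual}, and put $\rho_0=\rho_\sigma$. By
\eqref{eq:restriction}, $r_\sigma|_{G_E}$ and $r_{\sigma_{f,q}}|_{G_E}$
belong to one compatible system. So the former is automorphic. It is also
irreducible, and soluble descent shows that $r_\sigma$ is automorphic over
$\Q$. Finally, $\rho_0$ is unramified outside $p$ because $L$ and $\sigma$
are, and it is crystalline over $K$ by \eqref{eq:restriction}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $E_7$, apply Theorem~\ref{thm:lowering} to the representation of
Proposition~\ref{prop:initial}.

For $G_2$, let $\sigma$ be the $313$-adic representation of the level one
cusp form of weight $12$, twisted to have determinant $\epsilon^{-1}$. Its
residual image contains $\SL_2(\F_p)$ \cite{SD}. Through the principal
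homomorphism, $\Sym^6\sigma$ defines an odd normalized representation into
$\GG$. It is crystalline at $p$, unramified elsewhere, and automorphic
\cite{NT}. Its reduction is irreducible on $G_{\Q(\zeta_p)}$, and the
abelianization of its projective image has order at most $2$. So
Theorem~\ref{thm:lowering} applies with $C=\Q$.

In both cases the resulting $\pi$ is self-dual, because $\rho$ is
normalized. Letting the weight gaps grow gives infinitely many
infinitesimal characters.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:motive}]
Assertion (1) is local--global compatibility.

For (2), $r_{\ell,\iota}(\pi)$ is irreducible for a set of primes $\ell$ of
positive density \cite{PT}. For such $\ell$, let $\HH$ be the monodromy
group. It is connected, as in Lemma~\ref{lem:monodromy}. By Serre's theorem
that the formal character is independent of $\ell$, we may assume that
$\TT$ is a maximal torus of $\HH$. The reflection in a root of $\HH$
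preserves the weights of $V$, so it is a reflection in the Weyl group of
$E_7$. The root is thus proportional to a root of $E_7$. It is also a
difference of two weights of $V$, so it is a root of $E_7$. A proper root
subsystem of $E_7$ spans a proper sublattice of the root lattice, and $V$
would decompose according to its cosets. Hence $\HH$ has the same roots as
$\GG$, and is conjugate to it.

For (3) we argue as in \cite{E6}. Choose $\pi$ with all weight gaps greater
than $1$. By \cite{Shin}, over a suitable CM field, a twist of
$r=r_{p,\iota}(\pi)$ by an algebraic Hecke character is a subquotient of
the cohomology of an abelian scheme over a compact Shimura variety. Over a
finite extension $E'$, the inverse of that character occurs, up to a Tate
twist, in the cohomology of an abelian variety. Regard the product of the
two varieties as a scheme over $\Q$. Its cohomology has a Tate twist of
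$\Ind_{E'}^\Q(r|_{G_{E'}})$ as a subquotient, and this induced
representation contains $r$.
\end{proof}

\end{document}
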